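\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{num}[thm]{}
\numberwithin{equation}{thm}

\newcommand{\A}{\mathbf A}
\newcommand{\PP}{\mathbf P}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\E}{\mathcal E}
\newcommand{\kod}{\bar\kappa}
\newcommand{\pz}{\pi_0^{\A^1}}
\newcommand{\lt}{\langle t\rangle}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sing}{Sing}
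\newcommand{\TN}{\operatorname{TN}^\times}

\title{Motivic end spaces and the recognition of affine space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach to an algebraic variety an unstable motivic end space, built from its algebraic rays tending to infinity. It separates $\A^1$-contractible varieties having the same stable motivic homotopy type at infinity. Affine $3$-space is $\A^1$-chain connected at infinity, and the Koras-Russell cubic threefold is not. More generally, we prove an analog of the theorems of Stallings and Ramanujam: a smooth acyclic complex affine threefold with a nontrivial $\Gm$-action is isomorphic to $\A^3$ if and only if it is $\A^1$-chain connected at infinity. In every characteristic and every dimension at least three, we exhibit smooth affine $\A^1$-contractible varieties whose end spaces remain disconnected in the Morel-Voevodsky category. For an infinite family of Koras-Russell threefolds, the motivic homotopy type of the end space is a complete invariant.
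\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Context and motivation}

A contractible open manifold need not be Euclidean, and the difference is visible near infinity. Stallings \cite{Sta} proved that a contractible PL manifold of dimension at least five is Euclidean when it is simply connected at infinity. Ramanujam \cite{Ram} showed that the same condition characterizes the affine plane among smooth contractible complex surfaces. In higher complex dimension this test fails, because every smooth contractible affine variety passes it. The standard example is the Koras-Russell cubic, the case $(m,r,s)=(2,2,3)$ of the threefolds
\[
X(m,r,s)=\{x^my+x+z^r+w^s=0\}\subset\A^4,\qquad m,r,s\geq2,\quad \gcd(r,s)=1.
\]
In characteristic zero these threefolds are not isomorphic to $\A^3$ \cite{ML,KML}, although they are $\A^1$-contractible \cite{DF}.

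Asok and Doran \cite{AD} proposed to look for finer invariants in a motivic topology at infinity, and Asok and {\O}stv{\ae}r asked for an unstable motivic end space \cite[Question 4.4.10]{AO}. Dubouloz, D\'eglise and {\O}stv{\ae}r \cite{DDO} developed the stable theory, with the aim of separating varieties such as the cubic and $\A^3$. They found that their stable homotopy type at infinity $\Pi^\infty_k(X)$ takes the same value on all smooth $\A^1$-contractible varieties of a given dimension, and they expected an unstable theory to do better \cite[\S4.3]{DDO}. We construct an unstable invariant which does.

In topology, the end space is the space of proper rays \cite{HR}. We take as an algebraic ray a punctured henselian disc, mapped to $X$ with closed graph. Families of rays form a presheaf $\E(X)$, and hence an object of the motivic homotopy category $\mathcal H(k)$. We say that $X$ is \emph{$\A^1$-chain connected at infinity} if any two rays over a field are joined by a chain of $\A^1$-families of rays. We say that $X$ is \emph{$\A^1$-connected at infinity} if $\E(X)$ is connected in $\mathcal H(k)$. The first property implies the second. Section \ref{sec:rays} shows that $\E$ is functorial for proper maps and proper homotopies, that $\E(X)$ maps stably to $\Pi_k^\infty(X)$, and that $\A^n$ has both properties for $n\geq2$. Our main results are the following.

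\begin{itemize}
\item The Koras-Russell cubic is not $\A^1$-chain connected at infinity in any characteristic other than $2$ and $3$ (Theorem \ref{thm:cubic}).
\item A smooth $\ZZ$-acyclic complex affine threefold with a nontrivial $\Gm$-action is isomorphic to $\A^3$ if and only if it is $\A^1$-chain connected at infinity (Theorem \ref{thm:recognition}). This covers the Koras-Russell threefolds of all three kinds.
\item In every characteristic and every dimension $n\geq3$, some smooth affine $\A^1$-contractible variety $X$ is not $\A^1$-connected at infinity (Theorem \ref{thm:alldim}). In positive characteristic one can have $X\times\A^1\simeq\A^{n+1}$. Thus the counterexamples to cancellation of Asanuma and Gupta are detected at infinity, as the Whitehead manifold is.
\item Over an algebraically closed field of characteristic zero, two threefolds $X(m,r,s)$ with $\frac1m+\frac1r+\frac1s<1$ are isomorphic if and only if their end spaces are isomorphic in $\mathcal H(k)$ (Theorem \ref{thm:complete}).
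\end{itemize}

All four results rest on a confinement principle proved in Section \ref{sec:rigid}. Suppose that only one coordinate $y$ has a pole along a ray. The leading coefficients of the ray give a point of a degeneration of $X$. If no affine line passes through this point inside a level set of $y$, then no $\A^1$-family of rays can move it. For the cubic, the level sets are Ch\^atelet surfaces, and a norm equation excludes the lines.

The varieties in our examples were already known to differ from affine space, through their additive group actions \cite{ML,KML,Gup1,Gup2,DG}. What is new is that a homotopy invariant at infinity detects the difference, and characterizes $\A^3$ in the class above. We take the use of weight degenerations from Makar-Limanov's method. The rescaling in Lemma \ref{lm:dvr} is an algebraic form of Brody's reparametrization, and the norm argument is the classical descent on Ch\^atelet surfaces \cite{CTSS}. Henselian neighborhoods serve as motivic tubes in \cite{Lev}. The relation between $\A^1$-connectedness of a variety and its affine lines is studied in \cite{AM,CR}.

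Two limitations should be stated. First, $\E(X)$ resembles a space of $\Gm$-loops in the link at infinity, and its stabilization is in general larger than $\Pi_k^\infty(X)$. Second, when $\frac1m+\frac1r+\frac1s>1$, and in particular for the cubic, we prove only the failure of $\A^1$-chain connectedness at infinity. We do not determine the class of the end space in $\mathcal H(k)$ in those cases.

\subsection{Conventions}\label{sub:conv}

The base field $k$ is infinite and perfect. Varieties are separated and of finite type over $k$. A \emph{field} is a finitely generated extension of $k$, unless it is a field of series or an algebraic closure.

A presheaf of sets $\mathcal F$ on smooth affine $k$-schemes defines an object of $\mathcal H(k)$ \cite{MV}. We use three standard facts. The map of stalks $\mathcal F(F)\to\pz(\mathcal F)(F)$ is surjective for every field $F$ \cite[\S2, Cor.~3.22]{MV}. Every map from $\mathcal F$ to an $\A^1$-invariant Nisnevich sheaf of sets factors through $\pz(\mathcal F)$. Finally, $\mathcal F$ is $\A^1$-connected if every $\pz(\mathcal F)(F)$ is a point \cite[Lem.~6.1.3]{Mor}.

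The logarithmic Kodaira dimension $\kod$ is used only in characteristic zero. It is additive on products and invariant under finite \'etale covers. If $W\to V$ is a dominant morphism of smooth irreducible varieties of equal dimension, then $\kod(W)\geq\kod(V)$ \cite[Ch.~11]{Iit}.

\section{Rays and unstable homotopy at infinity}\label{sec:rays}

\subsection{The end space}

\begin{num}
For a $k$-algebra $R$, let $R\{t\}$ be the henselization of $R[t]$ along $(t)$, and put $R\lt=R\{t\}[t^{-1}]$. These constructions commute with filtered colimits, and $t$ lies in the Jacobson radical of $R\{t\}$. If $R$ is noetherian, then $R\lt\subset R((t))$ and $R\lt\cap R[[t]]=R\{t\}$.

We use Hensel's lemma in the following form. If an affine $k[t]$-scheme of finite type is smooth along its fiber over $t=0$, then every $R$-point of that fiber lifts to an $R\{t\}$-point over $k[t]$.
\end{num}

\begin{df}
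A \emph{ray} of a variety $X$ over $R$ is a $k$-morphism $\gamma\colon\Spec R\lt\to X$ such that the immersion
\[
\Spec R\lt\longrightarrow\Spec R\{t\}\times X
\]
is closed. The \emph{end space} $\E(X)$ is the functor sending $R$ to the set of rays over $R$.
\end{df}

\begin{num}\label{num:raycrit}
The condition is stable under base change, and $\E(X)$ commutes with filtered colimits by finite presentation. There are two useful reformulations.

If $\bar X$ is a compactification of $X$ with boundary $\partial X$, let $Y$ be the closure of the graph of $\gamma$ in $\Spec R\{t\}\times\bar X$. Then $\gamma$ is a ray if and only if the fiber $Y_0$ over $t=0$ maps into $\partial X$.

If $X$ is affine with coordinates $a_0,\dots,a_N$, then $\gamma$ is a ray if and only if
\begin{equation}\label{eq:ray}
1\in t\,R\{t\}[a_0(\gamma),\dots,a_N(\gamma)].
\end{equation}
\end{num}

\begin{lm}\label{lm:funct}
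Let $f\colon X\to X'$ be a morphism of varieties and let $\gamma\in X(R\lt)$. If $f\gamma$ is a ray, then so is $\gamma$. The converse holds if $f$ is proper.

Moreover, a morphism $H\colon X\times\A^1\to X'$ such that $(H,\mathrm{pr}_2)\colon X\times\A^1\to X'\times\A^1$ is proper induces a homotopy $\E(X)\times\A^1\to\E(X')$.
\end{lm}

\begin{proof}
An immersion is closed if and only if it is proper. Since $f$ is separated, this gives the first two assertions. Let $\gamma$ be a ray and $a\in R$. By these assertions, $(\gamma,a)$ and then $(H(\gamma,a),a)$ are rays. The graph of the latter lies in the closed copy of $\Spec R\{t\}\times X'$ on which the last coordinate equals $a$. Hence $H(\gamma,a)$ is a ray.
\end{proof}

\begin{df}
For a field $F$, \emph{chain equivalence} on $\E(X)(F)$ is the equivalence relation generated by $\gamma|_{u=0}\sim\gamma|_{u=1}$ for $\gamma\in\E(X)(F[u])$. The variety $X$ is \emph{$\A^1$-chain connected at infinity} if there is exactly one class for every $F$. It is \emph{$\A^1$-connected at infinity} if $\E(X)$ is $\A^1$-connected.
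\end{df}

By Section \ref{sub:conv}, the first property implies the second. The chain classes are the components of the simplicial set $\Sing\E(X)(F)$, whose $j$-simplices are the rays over the algebraic simplex $\Delta^j_F$.

\subsection{The end space of affine space}

\begin{prop}\label{prop:affine}
For every field $F$, the simplicial set $\Sing\E(\A^n)(F)$ is $(n-2)$-connected. In particular, $\A^n$ is $\A^1$-chain connected at infinity for $n\geq2$.
\end{prop}

\begin{proof}
The simplicial set is nonempty. Let $K$ be a finite subcomplex of dimension at most $n-2$. We show that its inclusion is null-homotopic.

For a nondegenerate $j$-simplex $\gamma$ of $K$, form $Y$ as in \ref{num:raycrit} with $\bar X=\PP^n$. Then $Y_0$ has dimension at most $j\leq n-2$, and it maps to the hyperplane at infinity $\PP^{n-1}_F$. Since $F$ is infinite, there is a nonzero $e\in F^n$ whose direction $[e]$ avoids all these finitely many images.

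The preimage of $[e]$ in $Y$ has closed image in $\Spec R\{t\}$, where $R=\mathcal O(\Delta^j_F)$. This image misses $t=0$, so it is empty. Projection from $[e]$ is therefore defined on $Y$, and it sends $Y_0$ to infinity. Thus $q\gamma$ is a ray, where $q\colon\A^n_F\to\A^{n-1}_F$ is the quotient by $Fe$.

By Lemma \ref{lm:funct}, $\gamma+ut^{-N}e$ is a ray over $R[u]$ for every $N$. For large $N$, so is $(1-u)\gamma+t^{-N}e$, since one of its coordinates is $t^{-N}$ times a unit of $R[u]\{t\}$. One value of $N$ works for all of $K$. These two homotopies commute with faces and degeneracies, so they induce simplicial homotopies contracting $K$ to the vertex $t^{-N}e$.
\end{proof}

\subsection{Comparison with stable homotopy at infinity}

\begin{num}
This subsection is not used later. We recall from \cite[\S\S4.1, 4.4]{DDO} the punctured tubular neighborhood $\TN(Y,Z)\in\mathrm{SH}(k)$ of a closed pair. It is functorial, and it inverts Nisnevich-excisive and cdh-excisive morphisms. There is a natural map $\TN(Y,Z)\to\Pi_k(Y-Z)$, which is invertible when $Z$ is the zero section of a vector bundle $Y$. Finally, $\TN(\bar X,\partial X)\simeq\Pi_k^\infty(X)$.
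\end{num}

\begin{prop}
Evaluation of rays induces a morphism $\Sigma^\infty\E(X)_+\to\Pi_k^\infty(X)$. For $X=\A^n$, its restriction along $\A^n-\{0\}\to\E(\A^n)$, $v\mapsto v/t$, is an isomorphism.
\end{prop}

\begin{proof}
Let $J$ be the category of triples $(U,U',\gamma)$. Here $U$ is smooth and affine, $U'\to U\times\A^1$ is affine \'etale and an isomorphism over $U\times\{0\}$, and $\gamma\colon U'-U\to X$ has closed graph in $U'\times X$. With $Y$ the closure of this graph in $U'\times\bar X$, there are natural morphisms of closed pairs
\[
(U\times\A^1,U)\longleftarrow(U',U)\longleftarrow(Y,Y_0)\longrightarrow(\bar X,\partial X).
\]
The first is Nisnevich-excisive and the second is cdh-excisive. Using $1\in\Gm$, we obtain natural maps
\[
\Sigma^\infty U_+\to\Sigma^\infty(U\times\Gm)_+\simeq\TN(U\times\A^1,U)\to\Pi^\infty_k(X).
\]
The functor from $J$ to the category of elements of $\E(X)$ is a fibration with cofiltered fibers, so it is cofinal. Passing to the colimit gives the required morphism.

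The rays $v/t$ extend to morphisms $(U\times\A^1,U)\to(\PP^n-\{0\},\PP^{n-1})$. We have
\[
\Pi_k^\infty(\A^n)\simeq\TN(\PP^n-\{0\},\PP^{n-1})\simeq\Sigma^\infty(\A^n-\{0\})_+,
\]
and under this identification the restriction in question is the identity.
\end{proof}

\section{Degenerations and rigid points}\label{sec:rigid}

\subsection{Adapted rays}

\begin{num}\label{num:degen}
Let $X=\Spec A$ be an integral affine variety. In this section we fix generators $y=a_0,a_1,\dots,a_N$ of $A$, and integer weights satisfying
\[
d_0>0,\qquad d_1,\dots,d_N\leq0.
\]
Put $b_i=t^{d_i}a_i\in A[t^{\pm1}]$ and $\mathcal X=\Spec k[t,b_0,\dots,b_N]$. This scheme is flat over $k[t]$ and equals $X\times\Gm$ over $t\neq0$. Let $X_0$ be its fiber over $t=0$, and set
\[
V=\{b_0\neq0\}\subset X_0.
\]
We assume that $V$ is smooth and irreducible. The weights define a $\Gm$-action on $V$ for which $b_0$ has weight $d_0$.

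If $A$ is graded and each $a_i$ is homogeneous of degree $d_i$, then $\mathcal X\simeq X\times\A^1$ and $V\simeq X-\{y=0\}$.
\end{num}

\begin{df}
A point $\gamma\in X(R\lt)$ is \emph{adapted} if all the $b_i(\gamma)$ lie in $R\{t\}$ and $b_0(\gamma)$ is a unit there. Reduction modulo $t$ then defines its \emph{initial point} $\ini(\gamma)\in V(R)$.

A point $v\in V(F)$ over a field is \emph{rigid} if every $k$-morphism $c\colon\A^1_F\to V$ with $c(0)=v$ is constant, that is, factors through $\Spec F$.
\end{df}

\begin{num}\label{num:lift}
Adapted points are rays by \eqref{eq:ray}. By Hensel's lemma, every $v\in V(R)$ is the initial point of an adapted ray. In the graded case one can take the orbit $t^{-1}\cdot v$.

For an arbitrary ray $\gamma$, we expand \eqref{eq:ray} in powers of $y$ and find that
\begin{equation}\label{eq:divides}
y(\gamma)\text{ divides }1-\varepsilon\text{ in }R\lt,\quad\text{for some }\varepsilon\in t\,R\{t\}[a_1(\gamma),\dots,a_N(\gamma)].
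\end{equation}
This is the form in which properness enters the next two lemmas.
\end{num}

\begin{lm}\label{lm:closed}
Let $R$ be a noetherian domain over $k$. A ray $\gamma$ over $R$ which is adapted over the fraction field of $R$ is adapted.
\end{lm}

\begin{proof}
The series $b_i(\gamma)$ have no negative terms, so they lie in $R\{t\}$. For $i\geq1$, so do the $a_i(\gamma)=t^{-d_i}b_i(\gamma)$. By \eqref{eq:divides}, $y(\gamma)$ is a unit of $R\lt$. Since $R$ is a domain, its lowest coefficient is a unit of $R$. This coefficient is the constant term of $b_0(\gamma)$.
\end{proof}

\begin{lm}\label{lm:dvr}
Let $O$ be a discrete valuation ring essentially of finite type over $k$, with residue field $F$. Let $\gamma$ be a ray over $O$. If $\gamma_F$ is adapted and its initial point $v$ is rigid, then $\gamma$ is adapted.
\end{lm}

\begin{proof}
Write $b_i(\gamma)=\sum_jb_{ij}t^j\in O((t))$. By hypothesis, $\ord b_{ij}>0$ for $j<0$, and $b_{00}$ is a unit. It suffices to show that $b_{ij}=0$ for all $j<0$. Suppose not, and put
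\[
\rho=\max\{-j/\ord b_{ij}\;:\;j<0,\ b_{ij}\neq0\}\in\QQ_{>0}.
\]
Consider the valuation $\nu(\sum_j f_jt^j)=\min_j(j+\rho\ord f_j)$ on $O((t))$. Its associated graded ring is the domain $F[S,T^{\pm1}]$, where $S$ and $T$ are the initial forms of a uniformizer and of $t$. These have degrees $\rho$ and $1$. The part of degree zero is $F[u]$, where $u=S^eT^{-e\rho}$ and $e$ is the denominator of $\rho$. Taking the part of degree zero gives a $k$-algebra homomorphism
\[
\{f:\nu(f)\geq0\}\longrightarrow F[u]
\]
which kills $t$.

By the choice of $\rho$, all the $b_i(\gamma)$ lie in the source, and at least one has nonconstant image. The constant terms of the images are the residues of the $b_{i0}$. We thus obtain a nonconstant morphism $c\colon\A^1_F\to X_0$ with $c(0)=v$.

For $i\geq1$ we have $\nu(a_i(\gamma))\geq-d_i\geq0$. Hence $\nu(\varepsilon)>0$ in \eqref{eq:divides}, and the initial form of $y(\gamma)$ divides $1$. The initial form of $b_0(\gamma)$ is therefore a unit of $F[S,T^{\pm1}]$. It has degree zero because $b_{00}$ is a unit, so it belongs to $F^\times$. Thus $c$ takes values in $V$, contrary to the rigidity of $v$.
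\end{proof}

\subsection{Components of the end space}

\begin{num}\label{num:Phi}
Let $n=\dim V$. Call $v\in V(F)$ \emph{generic} if it lies over the generic point of $V$ and $F/k(V)$ is separable. Equivalently, the map $v^*\Omega^n_V\to\Omega^n_{F/k}$ is nonzero. A morphism $f\colon U\to V$ from a smooth connected scheme is \emph{generic} if the associated $k(U)$-point is. By the description with forms, if a composite $fg$ is generic, then so is $f$.

For smooth connected $U$, set
\[
\Phi_V(U)=\{\text{generic morphisms }U\to V\}\sqcup\{*\}.
\]
Pullback is given by composition, with a nongeneric composite replaced by $*$. Taking products over connected components makes $\Phi_V$ a presheaf.
\end{num}

\begin{thm}\label{thm:criterion}
In the setting of \ref{num:degen}, the following hold.
\begin{enumerate}
\item Let $\gamma$ be an adapted ray over a field, with rigid initial point $v$. Every ray chain equivalent to $\gamma$ is adapted, with initial point $v$. Consequently, if $V$ has a rigid point over some field, then $X$ is not $\A^1$-chain connected at infinity.
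\item Suppose that all generic points of $V$, over all fields, are rigid. Then there is a morphism $\varphi\colon\pz\E(X)\to\Phi_V$ sending an adapted ray with generic initial point to that point. Consequently, $X$ is not $\A^1$-connected at infinity.
\item The hypothesis of (2) holds if $k$ has characteristic zero and $\kod(V)\geq0$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Let $\delta$ be a ray over $F[u]$ with $\delta|_{u=0}=\gamma$. By Lemma \ref{lm:dvr}, it is adapted over $F[u]_{(u)}$. By Lemma \ref{lm:closed}, it is adapted over $F[u]$. Its initial point is a morphism $\A^1_F\to V$ through $v$, so it is constant. This proves the first assertion.

Choose $\lambda\in k^\times$ with $\lambda^{d_0}\neq1$. Then $v$ and $\lambda\cdot v$ are distinct rigid points. By \ref{num:lift}, they give distinct chain classes.

(2) An \'etale morphism of connected schemes preserves and reflects genericity. Any two connected members of an \'etale cover of a smooth connected scheme have nonempty fiber product. Hence a descent datum for $\Phi_V$ consists either entirely of $*$ or entirely of morphisms, and it is effective in both cases. Thus $\Phi_V$ is a sheaf.

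Let $f\colon U\times\A^1\to V$ be generic. Over $k(U)(u_0)$, the curve $u\mapsto f(-,u_0+u)$ passes through a generic point, so it is constant. Hence $f$ comes from $U$, and $\Phi_V$ is $\A^1$-invariant.

Let $\gamma$ be a ray over a smooth connected $U=\Spec R$. Put $\varphi(\gamma)=\ini(\gamma)$ if $\gamma$ is adapted with generic initial point, and $\varphi(\gamma)=*$ otherwise. To prove naturality, let $g\colon U'\to U$ be a morphism of smooth connected affine schemes with $\varphi(g^*\gamma)\neq*$. It suffices to show that $\gamma$ is adapted.

Let $\mathfrak p_0\subset R$ be the image of the generic point of $U'$. Over its residue field $\kappa(\mathfrak p_0)\subset k(U')$, the ray $\gamma$ is adapted with generic initial point. A regular system of parameters at $\mathfrak p_0$ gives primes $\mathfrak p_0\supset\dots\supset\mathfrak p_l=0$ such that each $O_i=(R/\mathfrak p_{i+1})_{\mathfrak p_i}$ is a discrete valuation ring.

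Suppose $\gamma$ is adapted over $\kappa(\mathfrak p_i)$ with generic initial point. Then it is adapted over $O_i$ by Lemma \ref{lm:dvr}. Its initial point over $\kappa(\mathfrak p_{i+1})$ is again generic, because $\Omega^n_{O_i/k}$ is free. By induction, $\gamma$ is adapted over the fraction field of $R$, and Lemma \ref{lm:closed} applies.

The map $\varphi$ therefore exists and factors through $\pz\E(X)$. Over $k(V)$, its image contains the tautological point $\eta$ and the distinct point $\lambda\cdot\eta$.

(3) A nonconstant curve through a generic point spreads out to a dominant morphism $U\times\A^1\to V$ which is nonconstant on general lines. Replacing $U$ by a suitable smooth subvariety of dimension $n-1$ preserves dominance. Then $\kod(V)\leq\kod(U\times\A^1)=-\infty$.
\end{proof}

\section{End spaces of \texorpdfstring{$\A^1$}{A1}-contractible varieties}\label{sec:examples}

\subsection{The Koras-Russell cubic}

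\begin{num}\label{num:grading}
We grade the coordinate ring of $X(m,r,s)$ by
\[
\deg(x,y,z,w)=(-rs,\ (m-1)rs,\ -s,\ -r).
\]
Only $y$ has positive degree. Hence Section \ref{sec:rigid} applies with $V=\{y\neq0\}$, both for these weights and for their positive multiples.
\end{num}

\begin{thm}\label{thm:cubic}
If $\operatorname{char}k\neq2,3$, the cubic $x^2y+x+z^2+w^3=0$ is not $\A^1$-chain connected at infinity.
\end{thm}

\begin{proof}
Let $F_0=k(\xi_0,\omega_0)$ be the function field of the elliptic curve $\xi_0^2=1-\omega_0^3$. Put $F=F_0(\lambda)$ and $L=F(\sqrt{-\lambda})$, with $\lambda$ an indeterminate. Write $N$ for the norm of $L/F$.

The element $1-\omega_0$ is not a square in $F_0$, because neither $1-\omega_0$ nor $(1-\omega_0)(1-\omega_0^3)$ is a square in $k(\omega_0)$. It follows that $1-\omega_0$ is not a norm. Indeed, in a relation $1-\omega_0=\alpha^2+\lambda\beta^2$, the two terms on the right cannot have the same $\lambda$-adic valuation. So $\alpha$ and $\beta$ are integral, and reduction modulo $\lambda$ gives a contradiction.

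By Theorem \ref{thm:criterion}(1), it suffices to prove that the point $v\in V(F)$ given by
\[
y=\lambda^3/4,\qquad 2xy+1=\xi_0,\qquad z=0,\qquad w=\omega_0/\lambda
\]
is rigid. Along a curve $\A^1_F\to V$ through $v$, the unit $y$ is constant. The polynomials $\xi=2xy+1$, $\zeta=\lambda z$ and $\omega=\lambda w$ in $F[u]$ then satisfy
\[
N(f)=1-\omega^3=(1-\omega)(1+\omega+\omega^2),\qquad\text{where } f=\xi+\sqrt{-\lambda}\,\zeta\in L[u].
\]
If $\omega$ is constant, then $f$ is a unit of $L[u]$ and the curve is constant.

Suppose $\omega$ is not constant, and let $c$ be the leading coefficient of $1-\omega$. Comparing leading coefficients shows that $c^3$ is a norm. Hence so is $c$. Let $h\in L[u]$ be the largest monic divisor of $f$ all of whose roots are roots of $1-\omega$. The two factors of $1-\omega^3$ are coprime, so $1-\omega=c\,N(h)$. Setting $u=0$ shows that $1-\omega_0$ is a norm, a contradiction.
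\end{proof}

\subsection{Koras-Russell threefolds of the first kind}

In this subsection $k$ is algebraically closed of characteristic zero. All the $X(m,r,s)$ are then $\A^1$-contractible \cite[Thm.~1]{DF}.

\begin{prop}\label{prop:firstkind}
If $\frac1m+\frac1r+\frac1s\leq1$, then $\kod(V)\geq0$, and $X(m,r,s)$ is not $\A^1$-connected at infinity. If the inequality is strict, then $\kod(V)=2$.
\end{prop}

\begin{proof}
Let $P=\{y=1\}$, the smooth surface $x^m+x+z^r+w^s=0$. The action map $\Gm\times P\to V$ is finite \'etale, so $\kod(V)=\kod(P)$.

The closure $\bar P$ of $P$ in $\PP(1,rs,ms,mr)$ is quasi-smooth of degree $mrs$, and its boundary $D$ is quasi-smooth. So the pair $(\bar P,D)$ is log canonical. By adjunction, $K_{\bar P}+D$ is $\QQ$-linearly equivalent to $\mathcal O(mrs-rs-ms-mr)$. This class is trivial in the case of equality, and ample otherwise. We conclude by Theorem \ref{thm:criterion}.
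\end{proof}

\begin{rem}
For the deformations $x^my+xq(x)+z^r+w^s=0$ of \cite{DF}, with $q(0)=1$, the same weights give the same $V$. Proposition \ref{prop:firstkind} therefore applies to them as well.
\end{rem}

\begin{thm}\label{thm:complete}
Let $X=X(m,r,s)$ and $X'=X(m',r',s')$, where both triples satisfy the strict inequality of Proposition \ref{prop:firstkind}. If the sheaves $\pz\E(X)$ and $\pz\E(X')$ are isomorphic, then $m=m'$ and $\{r,s\}=\{r',s'\}$. In particular, $\E(X)\simeq\E(X')$ in $\mathcal H(k)$ if and only if $X\simeq X'$.
\end{thm}

\begin{proof}
For $n>0$, let $\sigma_n\colon V\to\pz\E(X)$ be the map $v\mapsto t^{-n}\cdot v$. Let $\varphi_n$ be the morphism of Theorem \ref{thm:criterion}(2) for the weights multiplied by $n$. Then $\varphi_n\sigma_n\in\Phi_V(V)$ is the identity of $V$. We use primes for the corresponding objects on $X'$.

Let $\theta\colon\pz\E(X)\to\pz\E(X')$ be an isomorphism. Let $\eta$ be the tautological point of $V$ over $F=k(V)$, and represent $\theta\sigma_1(\eta)$ by a ray $\gamma$ of $X'$ over $F$.

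\emph{Step 1: the class of $\gamma$ depends only on its leading terms.} Write the nonzero coordinates of $\gamma$ as $t^{e_i}v_i$, with $v_i\in F\{t\}^\times$ for $i\in I$. Some $e_i$ is negative. In the equation of $X'$, substitute $t^{e_i}U_i$ for these coordinates and $0$ for the others. After dividing by the largest possible power of $t$, we get a closed subscheme $\mathcal W\subset\A^1\times\Gm^I$. The equation vanishes identically only if $y$ is the sole nonzero coordinate, and in that case we take $\mathcal W=\A^1\times\Gm$.

The fiber $W$ over $t=0$ is cut out by a sum of some of the four monomials. Their exponent vectors are linearly independent, so $\mathcal W\to\A^1$ is smooth along $W$. Moreover $\dim W\leq3$, with equality only when $|I|=4$.

Every $R\{t\}$-point of $\mathcal W$ over $k[t]$ defines a ray. Lifting the identity of $W$ by Hensel's lemma thus gives a map $\sigma\colon W\to\pz\E(X')$. Let $v'\in W(F)$ be the reduction of $(v_i)$. Any two lifts of $v'$ are joined by a lift over $F[u]\{t\}$: interpolate linearly in \'etale coordinates at $v'$, and use the unique lifting property of \'etale maps. Hence $\sigma(v')=[\gamma]$.

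\emph{Step 2: $V$ and $V'$ are isomorphic.} The section $\varphi_1\theta^{-1}\sigma\in\Phi_V(W)$ takes the value $\eta$ at $v'$. So the component $W_0$ of $W$ containing $v'$ dominates $V$. It therefore has dimension $3$, and $\kod(W_0)\geq2$.

If at most three monomials occurred in its equation, $W_0$ would be stable under a two-dimensional subtorus of $\Gm^4$. It would then be the product of $\Gm^2$ and a curve, so that $\kod(W_0)\leq1$. Hence all four monomials have the same order in $t$. As $\gcd(r',s')=1$, this means that $(e_i)=-n\deg(x,y,z,w)$ for some integer $n\neq0$. Then $W=X'\cap\Gm^4$, and we may take $\sigma(v)=t^{-n}\cdot v$.

If $n<0$, this formula defines rays on all of $X'-\{x=z=w=0\}$. We would obtain a dominant morphism from this variety to $V$. That is impossible, since the former has only constant units. So $n>0$, and $\sigma$ extends to $\sigma'_n$.

It follows that $g=\varphi_1\theta^{-1}\sigma'_n$ is a morphism $V'\to V$ with $g(v')=\eta$. In particular, $v'$ is generic. The section $h=\varphi'_n\theta\sigma_1\in\Phi_{V'}(V)$ takes the value $v'$ at $\eta$, so it is a morphism with $gh=\mathrm{id}_V$. Thus $h$ is a closed immersion between smooth irreducible threefolds, and hence an isomorphism.

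\emph{Step 3: $V$ determines the exponents.} Two $\Gm$-actions on $V$ with different general orbits would give a dominant morphism to $V$ from the product of $\Gm^2$ and a curve. Since $\kod(V)=2$, the faithful $\Gm$-action on $V$ is therefore unique up to inversion. By \ref{num:grading}, the orders of its stabilizers are $1$, $r$, $s$, $rs$ and $(m-1)rs$. These numbers determine $\{r,s\}$ and $m$.
\end{proof}

\subsection{Higher dimensions and positive characteristic}

\begin{num}\label{num:higher}
Let $n\geq3$ and $M=(x_1\cdots x_{n-2})^m$. We consider the following smooth hypersurfaces $X\subset\A^{n+1}$.

In characteristic zero, take $m,r,s\geq14$ with $\gcd(r,s)=1$, and let $X$ be given by
\[
My+x_1+z^r+w^s=0.
\]
This variety is $\A^1$-contractible \cite{DF}, \cite[\S2]{DG}.

In characteristic $p>0$, take $m,q\geq2$ with $p\nmid q$, and let $X$ be given by
\[
My+w+(z^p+w^q)^p=0.
\]
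Then $X\times\A^1\simeq\A^{n+1}$ \cite{Asa,Gup2}, so $X$ is again $\A^1$-contractible.
\end{num}

\begin{thm}\label{thm:alldim}
None of the varieties in \ref{num:higher} is $\A^1$-connected at infinity. In particular, $\E(X)$ and $\E(\A^n)$ are not isomorphic in $\mathcal H(k)$.
\end{thm}

\begin{proof}
In characteristic zero, give $(x_1,y,z,w)$ the degrees of \ref{num:grading}. In characteristic $p$, give them the degrees $(-1,m,0,0)$. The other variables have degree zero. By Theorem \ref{thm:criterion}(2), it suffices to show that a curve $\A^1_F\to V=\{y\neq0\}$ whose value at $0$ is generic is constant. We regard the coordinates as polynomials in $F[u]$, with $y\in F^\times$.

\emph{Characteristic zero.} No nonempty proper subsum of the four monomials vanishes, since none does at the generic point. We use the inequality of Brownawell and Masser \cite{BM}: a vanishing sum of four $\Sigma$-units on $\PP^1$, with no vanishing proper subsum, has projective height at most $3|\Sigma|$.

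Let $D$ be the largest degree of the four monomials. Their greatest common divisor divides $x_1$, so the height is at least $D-D/14$. We can take for $\Sigma$ the point $\infty$ together with the roots of $x_1\cdots x_{n-2}zw$ in $\bar F$. Then $|\Sigma|\leq1+3D/14$. Thus $13D/14\leq3+9D/14$, and so $D<14$. Every coordinate is therefore constant.

\emph{Characteristic $p$.} The functions $x_1,\dots,x_{n-2},y,z$ are \'etale coordinates on $X$, and $F/k(V)$ is separable. So there is a $k$-derivation $\partial$ of $F$ with $\partial y=1$ and $\partial(x_i(0))=0$ for all $i$. Extend it to $F[u]$ by $\partial u=0$. It does not increase degrees.

The equation gives $\partial w=-\partial(My)$. This polynomial is divisible by $(x_1\cdots x_{n-2})^{m-1}$, and its value at $0$ is $-M(0)\neq0$. Hence
\[
\deg w\geq\deg\partial w\geq\tfrac12\deg M.
\]
Put $h=z^p+w^q$. Then $\partial h=qw^{q-1}\partial w\neq0$, so $\deg h\geq\deg w+\frac12\deg M$. From $h^p=-My-w$ we get
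\[
2\deg w+\deg M\leq p\deg h\leq\max(\deg M,\deg w).
\]
This forces $\deg w=0$, and then $\deg M=0$. By the equation, $z$ is constant too.
\end{proof}

\section{Recognition of affine three-space}\label{sec:recognition}

In this section $k=\CC$, and cohomology means singular cohomology of the complex points.

\subsection{Reduction to a level surface}

\begin{thm}\label{thm:recognition}
Let $X$ be a smooth $\ZZ$-acyclic complex affine threefold with a nontrivial $\Gm$-action. Then $X\simeq\A^3$ if and only if $X$ is $\A^1$-chain connected at infinity.
\end{thm}

Necessity is Proposition \ref{prop:affine}. For the rest of the proof, we assume that $X$ is $\A^1$-chain connected at infinity. We may also assume that the action is faithful.

\begin{num}\label{num:setup}
The graded ring $A=\mathcal O(X)$ is factorial and has only constant units \cite{Fuj}. So invariant divisors have homogeneous equations, and the canonical bundle has a homogeneous generator.

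By Smith theory \cite[Ch.~III]{Bre}, the fixed locus $X^{\Gm}$ is $\ZZ$-acyclic, and the fixed locus of a finite $p$-subgroup is $\mathbb F_p$-acyclic. In particular these smooth varieties are nonempty and connected. The sets $X^{\pm}$ of points $x$ for which $\lim_{\lambda\to0}\lambda^{\pm1}\cdot x$ exists are closed, and they are vector bundles over $X^{\Gm}$ \cite{BB,BH}.

If neither bundle has rank one, then $X$ is a vector bundle over a point or over $\A^1$, and we are done. After inverting the action, we may therefore assume that the tangent space at a fixed point $o$ has exactly one positive weight $a$.

Then $X^-$ is a smooth acyclic divisor, with a homogeneous equation $y$ of degree $a$. Every homogeneous function of positive degree vanishes on $X^-$, so it is divisible by $y$. By induction on the degree, $A$ is generated by $y$ and homogeneous elements of nonpositive degree. Theorem \ref{thm:criterion}(1) now shows that
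\begin{equation}\label{eq:norigid}
V=X-X^-\text{ has no rigid point over any field.}
\end{equation}
\end{num}

\begin{num}\label{num:P}
Put $P=\{y=1\}$ and $G=\mu_a$. Then $V=(\Gm\times P)/G$. The map $y\colon V\to\Gm$ is a fiber bundle with fiber $P$, and its monodromy is a generator $\tau$ of $G$. The fiber $\ell$ of $X^+$ over $o$ is a line with coordinate $y$. It meets $P$ in a single point $p_0$, which is fixed by $G$.

It suffices to prove that $P\simeq\A^2$. Indeed, if $\dim X^{\Gm}=2$, then $X=X^+\simeq P\times\A^1$. Otherwise $X^-$ is a vector bundle over a point or over $\A^1$, so $X^-\simeq\A^2$. All closed fibers of $y$ are then planes. The generic fiber is a form of the plane, hence a plane \cite{Kam}. An $\A^2$-fibration over $\A^1_\CC$ is trivial \cite{Sat,BCW}, so $X\simeq\A^3$.
\end{num}

\begin{lm}\label{lm:wang}
Let $\Lambda$ be $\ZZ$ or $\QQ$. Let $Z\subset X$ be a smooth closed $\Gm$-stable $\Lambda$-acyclic subvariety, such that the scheme $Z\cap X^-$ is a smooth $\Lambda$-acyclic divisor of $Z$. Then $Z\cap P$ is connected, and $\tau-1$ is bijective on $H^i(Z\cap P,\Lambda)$ for $i>0$.
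\end{lm}

\begin{proof}
A meridian of the divisor maps under $y$ to a generator of $\pi_1(\Gm)$, so the fiber $Z\cap P$ is connected. By the Gysin sequence, $y\colon Z\cap V\to\Gm$ induces an isomorphism in cohomology with coefficients in $\Lambda$. The assertion follows from the Wang sequence.
\end{proof}

\begin{num}
The lemma applies to $Z=X$ with $\Lambda=\ZZ$. By \eqref{eq:norigid} and Theorem \ref{thm:criterion}(3), we have $\kod(P)=\kod(V)=-\infty$. The theorem of Fujita, Miyanishi and Sugie then gives a surjective morphism $\pi\colon P\to B$ onto a smooth curve, with general fiber $\A^1$. Such a fibration is an $\A^1$-bundle when all its fibers are irreducible and reduced. See \cite[Ch.~3]{Miy} for both facts.

We distinguish two cases, according to whether $G$ preserves the subfield $\CC(B)\subset\CC(P)$.
\end{num}

\subsection{Invariant fibrations}

\begin{prop}\label{prop:invariant}
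If $G$ preserves $\CC(B)$, then $P\simeq\A^2$.
\end{prop}

\begin{proof}
The group $G$ acts on $B$, and $\pi$ is equivariant. Choose a finite nonempty $G$-stable set $\Sigma\subset B$ outside which $\pi$ is an $\A^1$-bundle. Let $L_b$ be the free abelian group on the components of $\pi^{-1}(b)$. The localization sequence takes the form
\[
H^1(B-\Sigma,\ZZ)\longrightarrow\bigoplus_{b\in\Sigma}L_b\longrightarrow H^2(P,\ZZ)\longrightarrow0.
\]
The image of the first map lies in the span of the cycles $\pi^*b$. Hence $\bigoplus_bL_b/\ZZ\pi^*b$ is a quotient of $H^2(P,\ZZ)$, and its $G$-coinvariants vanish by Lemma \ref{lm:wang}.

For each $b$, this means that the stabilizer of $b$ is transitive on the components of $\pi^{-1}(b)$, and that their multiplicities add up to $1$. So $\pi$ is an $\A^1$-bundle and $H^*(P,\ZZ)=H^*(B,\ZZ)$. Since $\tau$ acts trivially on $H^2$ of a complete curve, $B$ is affine. Since $H^1(B,\QQ)^G=0$, we have $B/G\simeq\A^1=\Spec\CC[f]$.

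The cyclic cover $B\to\A^1$ is totally ramified at $\pi(p_0)$, say over $f=c_0$. Suppose it has another branch point $c_1$, and let $q$ be a prime dividing the ramification index there. Regard $f$ as a $\Gm$-invariant function on $V$. The divisors of $f-c_0$ and $f-c_1$ on $V$ are divisible by $q$.

The ring $\mathcal O(V)$ is factorial with units $\CC^\times y^{\ZZ}$. So each $f-c_i$ is a power of $y$ times a $q$-th power. On restricting to $P$, both become $q$-th powers in $\CC(P)$, and hence in $\CC(B)$. The cyclic extension $\CC(B)/\CC(f)$ then has a subextension with group $(\ZZ/q)^2$, which is absurd.

Thus $B\to\A^1$ has at most one branch point. It follows that $B\simeq\A^1$ and $P\simeq\A^2$.
\end{proof}

\subsection{Fibrations moved by the monodromy}

\begin{num}\label{num:two}
Assume now that $G$ does not preserve $\CC(B)$. Then $\pi$ and $\pi\tau$ have different general fibers. Each base is dominated by a fiber of the other fibration, so $B$ is $\A^1$ or $\PP^1$, and $P$ is rational. A unit on $P$ is constant along both fibrations, hence constant. It follows that $H^1(P,\QQ)=0$.

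Let $\bar P$ be a smooth projective $G$-equivariant compactification of $P$. Since $P$ contains a cylinder over a rational curve, all components of $\bar P-P$ are rational.
\end{num}

\begin{lm}\label{lm:genus}
No subgroup $H=\mu_p$ of prime order in $G$ fixes pointwise a curve of positive genus in $P$.
\end{lm}

\begin{proof}
Suppose $H$ fixes a curve of genus $g>0$. By the theorem of Bogomolov and Prokhorov \cite[Thm.~1.1]{BP}, we have $H^1(H,\Pic\bar P)\simeq(\ZZ/p)^{2g}\neq0$.

Put $L=\CC(\lambda)$ and $K=\CC(\lambda^p)$, and identify $\mathrm{Gal}(L/K)$ with $H$. The fiber $Q$ of $y$ over the $K$-point $\lambda^a$ is the twist $(P\times\Spec L)/H$. It has the smooth compactification $\bar Q=(\bar P\times\Spec L)/H$. By Tsen's theorem and the Hochschild-Serre spectral sequence, $\Br(\bar Q)$ contains $H^1(H,\Pic\bar P)$. Choose a nonzero $\beta\in\Br(\bar Q)$.

The class $\beta$ vanishes at every point of $\bar Q-Q$. Indeed, by Tsen's theorem, finite extensions of $K$ have trivial Brauer group, and the normalized boundary components are projective lines over such extensions. On the other hand, $\beta$ is nonzero at the tautological point $\eta$ of $Q$ over $F=K(Q)$, because $\bar Q$ is regular.

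By \eqref{eq:norigid}, there is a nonconstant $c\colon\A^1_F\to V$ with $c(0)=\eta$. The function $y$ is constant along $c$, so $c$ factors through $Q$. It extends to $\PP^1_F\to\bar Q$, and $\infty$ maps to the boundary because $Q$ is affine. Then $c^*\beta\in\Br(\PP^1_F)=\Br(F)$ is zero at $\infty$ and nonzero at $0$, a contradiction.
\end{proof}

\begin{lm}\label{lm:fixed}
For every prime $p$ dividing $a$, the fixed locus $C_p=P^{\mu_p}$ is a point or an affine line.
\end{lm}

\begin{proof}
The smooth connected variety $Z=X^{\mu_p}$ contains $\ell$ and differs from $X$. If $Z=\ell$, then $C_p=\{p_0\}$.

Otherwise $Z$ is a surface. Both $Z$ and $Z\cap X^-=(X^-)^{\mu_p}$ are smooth and $\mathbb F_p$-acyclic, hence $\QQ$-acyclic. By Lemmas \ref{lm:wang} and \ref{lm:genus}, $C_p$ is a connected rational affine curve with $H^1(C_p,\QQ)^G=0$. It is therefore the complement of a single $G$-orbit in $\PP^1$.

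Suppose this orbit has more than one point. Then $G$ acts on $\PP^1$ by rotations through a nontrivial character $\chi$, and $C_p$ contains both fixed points $p_0$ and $p_1$. The tangent characters at these points are $\chi$ and $\chi^{-1}$. The curve $C_p$ is cut out in $X$ by $y-1$ and a homogeneous equation of $Z$. By adjunction, it carries a nowhere vanishing $1$-form which is an eigenvector of $G$. Hence $\chi=\chi^{-1}$. We have shown, for every $p$, that if $C_p$ is a curve other than $\A^1$, then $G$ acts on it through a group of order two with two fixed points.

Assume that this happens for some $p$. The Sylow $2$-subgroup $G_2$ of $G$ then acts nontrivially on $C_p$. The smooth connected variety $X^{G_2}$ contains $\ell$ and the point $p_1\notin\ell$. So it is a surface, and it equals $X^{\mu_2}$. Thus $C_2$ is a curve fixed pointwise by $G_2$. In particular $C_2\neq C_p$, and the previous paragraph shows that $C_2\simeq\A^1$.

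Since $G$ fixes the two points $p_0,p_1\in C_2$, it acts trivially on $C_2$. Then $C_2\subset C_p$, so $C_2=C_p$. This is a contradiction.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:recognition}]
By \ref{num:P} and Proposition \ref{prop:invariant}, it remains to show that $P\simeq\A^2$ in the situation of \ref{num:two}.

For $g\in G$ with $g\neq1$, Lemma \ref{lm:fixed} shows that $P^g$ is a point or a line. The Lefschetz formula gives
\[
1=\chi(P^g)=1+\operatorname{tr}\big(g\mid H^2(P,\QQ)\big).
\]
So all these traces vanish, and $\dim H^2(P,\QQ)=|G|\dim H^2(P,\QQ)^G$. This is zero by Lemma \ref{lm:wang}. Thus $P$ is $\QQ$-acyclic, and $\Pic P$ is finite.

If $B$ were $\PP^1$, a fiber of $\pi$ would have infinite order in $\Pic P$. Hence $B=\A^1$, and the two fibrations come from two algebraically independent $\mathbf G_a$-actions. Masuda and Miyanishi \cite{MM} proved that a smooth $\QQ$-acyclic affine surface with two such actions is of the form
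\[
\{uv=z^e-1\}/\mu_e,\qquad\zeta\cdot(u,v,z)=(\zeta u,\zeta^{-1}v,\zeta^jz),\qquad e\geq1,\quad\gcd(j,e)=1.
\]
The nowhere vanishing $2$-forms on the cover are the constant multiples of $du\wedge dz/u$, on which $\zeta$ acts by $\zeta^j$. But $P$ has trivial canonical bundle by adjunction, so one of these forms is invariant. Hence $e=1$ and $P\simeq\A^2$.
\end{proof}

\begin{cor}
No nontrivial Koras-Russell threefold is $\A^1$-chain connected at infinity.
\end{cor}

\begin{proof}
These are smooth contractible affine threefolds with a $\Gm$-action \cite{KR}, and they are not isomorphic to $\A^3$ \cite{KML}.
\end{proof}

\begin{rem}
The proof of Theorem \ref{thm:recognition} uses neither the classification in \cite{KR} nor the linearization theorem for $\Gm$-actions on $\CC^3$ \cite{KKMR}. Connectedness at infinity enters only through \eqref{eq:norigid}. We do not know whether the theorem holds without a group action.
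\end{rem}

\begin{thebibliography}{99}

\bibitem{Asa} T.~Asanuma, \emph{Polynomial fibre rings of algebras over Noetherian rings}, Invent. Math. 87 (1987).

\bibitem{AD} A.~Asok and B.~Doran, \emph{On unipotent quotients and some $\A^1$-contractible smooth schemes}, Int. Math. Res. Pap. (2007).

\bibitem{AM} A.~Asok and F.~Morel, \emph{Smooth varieties up to $\A^1$-homotopy and algebraic h-cobordisms}, Adv. Math. 227 (2011).

\bibitem{AO} A.~Asok and P.~A.~{\O}stv{\ae}r, \emph{$\A^1$-homotopy theory and contractible varieties: a survey}, arXiv:1903.07851.

\bibitem{BCW} H.~Bass, E.~Connell and D.~Wright, \emph{Locally polynomial algebras are symmetric algebras}, Invent. Math. 38 (1977).

\bibitem{BH} H.~Bass and W.~Haboush, \emph{Linearizing certain reductive group actions}, Trans. Amer. Math. Soc. 292 (1985).

\bibitem{BB} A.~Bia{\l}ynicki-Birula, \emph{Some theorems on actions of algebraic groups}, Ann. of Math. 98 (1973).

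\bibitem{BP} F.~Bogomolov and Yu.~Prokhorov, \emph{On stable conjugacy of finite subgroups of the plane Cremona group, I}, Cent. Eur. J. Math. 11 (2013).

\bibitem{Bre} G.~Bredon, \emph{Introduction to compact transformation groups}, Academic Press, 1972.

\bibitem{BM} W.~D.~Brownawell and D.~Masser, \emph{Vanishing sums in function fields}, Math. Proc. Cambridge Philos. Soc. 100 (1986).

\bibitem{CR} U.~Choudhury and B.~Roy, \emph{$\A^1$-connected components and characterisation of $\A^2$}, arXiv:2112.13089.

\bibitem{CTSS} J.-L.~Colliot-Th\'el\`ene, J.-J.~Sansuc and P.~Swinnerton-Dyer, \emph{Intersections of two quadrics and Ch\^atelet surfaces, I, II}, J. Reine Angew. Math. 373, 374 (1987).

\bibitem{DDO} A.~Dubouloz, F.~D\'eglise and P.~A.~{\O}stv{\ae}r, \emph{Punctured tubular neighborhoods and stable homotopy at infinity}, arXiv:2206.01564.

\bibitem{DF} A.~Dubouloz and J.~Fasel, \emph{Families of $\A^1$-contractible affine threefolds}, Algebr. Geom. 5 (2018), arXiv:1512.01933.

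\bibitem{DG} A.~Dubouloz and P.~Ghosh, \emph{Algebraic families of higher dimensional $\A^1$-contractible affine varieties non-isomorphic to affine spaces}, arXiv:2501.09613.

\bibitem{Fuj} T.~Fujita, \emph{On the topology of non-complete algebraic surfaces}, J. Fac. Sci. Univ. Tokyo 29 (1982).

\bibitem{Gup1} N.~Gupta, \emph{On the cancellation problem for the affine space $\A^3$ in characteristic $p$}, Invent. Math. 195 (2014).

\bibitem{Gup2} N.~Gupta, \emph{On Zariski's cancellation problem in positive characteristic}, Adv. Math. 264 (2014).

\bibitem{HR} B.~Hughes and A.~Ranicki, \emph{Ends of complexes}, Cambridge University Press, 1996.

\bibitem{Iit} S.~Iitaka, \emph{Algebraic geometry}, Graduate Texts in Mathematics 76, Springer, 1982.

\bibitem{KKMR} S.~Kaliman, M.~Koras, L.~Makar-Limanov and P.~Russell, \emph{$\CC^*$-actions on $\CC^3$ are linearizable}, Electron. Res. Announc. Amer. Math. Soc. 3 (1997).

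\bibitem{KML} S.~Kaliman and L.~Makar-Limanov, \emph{On the Russell-Koras contractible threefolds}, J. Algebraic Geom. 6 (1997).

\bibitem{Kam} T.~Kambayashi, \emph{On the absence of nontrivial separable forms of the affine plane}, J. Algebra 35 (1975).

\bibitem{KR} M.~Koras and P.~Russell, \emph{Contractible threefolds and $\CC^*$-actions on $\CC^3$}, J. Algebraic Geom. 6 (1997).

\bibitem{Lev} M.~Levine, \emph{Motivic tubular neighborhoods}, Doc. Math. 12 (2007).

\bibitem{ML} L.~Makar-Limanov, \emph{On the hypersurface $x+x^2y+z^2+t^3=0$ in $\CC^4$ or a $\CC^3$-like threefold which is not $\CC^3$}, Israel J. Math. 96 (1996).

\bibitem{MM} K.~Masuda and M.~Miyanishi, \emph{The additive group actions on $\QQ$-homology planes}, Ann. Inst. Fourier 53 (2003).

\bibitem{Miy} M.~Miyanishi, \emph{Open algebraic surfaces}, CRM Monograph Series 12, Amer. Math. Soc., 2001.

\bibitem{Mor} F.~Morel, \emph{The stable $\A^1$-connectivity theorems}, $K$-Theory 35 (2005).

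\bibitem{MV} F.~Morel and V.~Voevodsky, \emph{$\A^1$-homotopy theory of schemes}, Publ. Math. IH\'ES 90 (1999).

\bibitem{Ram} C.~P.~Ramanujam, \emph{A topological characterisation of the affine plane as an algebraic variety}, Ann. of Math. 94 (1971).

\bibitem{Sat} A.~Sathaye, \emph{Polynomial ring in two variables over a D.V.R.: a criterion}, Invent. Math. 74 (1983).

\bibitem{Sta} J.~Stallings, \emph{The piecewise-linear structure of Euclidean space}, Proc. Cambridge Philos. Soc. 58 (1962).

\end{thebibliography}

\end{document}
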